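\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\BH}{\mathbb H}\newcommand{\BL}{\mathbb L}\newcommand{\BD}{\mathbb D}
\newcommand{\cG}{\check G}\newcommand{\cD}{\check{\mathbb D}}\newcommand{\GF}{\mathscr G_F}
\newcommand{\CO}{\mathcal O}\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CU}{\mathcal U}\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}\newcommand{\CP}{\mathcal P}
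\newcommand{\CR}{\mathcal R}\newcommand{\CC}{\mathcal C}\newcommand{\CT}{\mathcal T}
\newcommand{\rH}{\mathrm H}\newcommand{\Hb}{\mathrm H_{\mathrm b}}\newcommand{\rM}{\mathrm M}
\newcommand{\et}{\text{\rm\'et}}\newcommand{\wot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spd}{Spd}
\newcommand{\nrd}{\mathrm{nrd}}\newcommand{\LL}{\mathrm{LL}}\newcommand{\JL}{\mathrm{JL}}
\newcommand{\lalg}{\mathrm{lalg}}\newcommand{\St}{\mathrm{St}}\newcommand{\Log}{\mathrm{Log}}

\title[Local systems on the Drinfeld tower]{Cohomology of $p$-adic local systems on the Drinfeld tower over an arbitrary $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vanhaecke, extending work of Colmez, Dospinescu and Nizio{\l}, computed the multiplicities of Galois representations in the $p$-adic \'etale cohomology of the Drinfeld tower of $\mathrm{GL}_2(\Qp)$, with coefficients in the symmetric powers of the universal local system. We extend his theorem to $\mathrm{GL}_2(F)$, for every $p$ and every finite extension $F$ of $\Qp$, for irreducible representations of dimension at least $2$ with distinct Sen weights. Up to twist, those which occur are exactly the two-dimensional de Rham representations of discrete series type and their degenerations with $N=0$. The multiplicity is the Jacquet--Langlands representation tensored with the dual of a non-zero unitary Banach representation of $\mathrm{GL}_2(F)$. The main point is to produce classes without a $p$-adic Langlands correspondence. We write the cohomology, with suitable coefficients, in a form that is symmetric in $[F:\Qp]+1$ copies of the Fargues--Fontaine curve. Averaging a Hyodo--Kato class over the symmetric group then removes its poles.
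\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $F$ an extension of $\Qp$ of finite degree $d$, with uniformizer $\varpi$, residue field $\FF_q$, completed algebraic closure $C$ and absolute Galois group $\GF$. Put $G=\mathrm{GL}_2(F)$, and let $\cG$ be the unit group of the quaternion division algebra over $F$. Coefficients lie in a finite extension $L$ of $\Qp$, which we enlarge whenever necessary. Let $\Sigma$ be the set of the $d$ embeddings $F\to L$.

For $F=\Qp$, the $p$-adic \'etale cohomology of the Drinfeld tower realizes the $p$-adic Langlands correspondence. This was proved by Colmez, Dospinescu and Nizio{\l} \cite{CDN1} in weights $(0,1)$ and by Vanhaecke \cite{V1} in all regular weights. The introduction of \cite{CDN1} points out that the multiplicity spaces make sense for every $F$. In this paper we determine which regular representations occur, for every $F$.

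\subsection{The tower and its local systems}

Let $\BH=\mathbb P^1_F\setminus\mathbb P^1(F)$, and let $\rM^n$ be the model over $F$ of the quotient by $\varpi^{\ZZ}$ of Drinfeld's $n$-th covering. The tower $\rM^\infty\to\BH$ is Galois with group $\cG/\varpi^{\ZZ}$.

A \emph{weight} is a family $\lambda=(\lambda_{1,\tau},\lambda_{2,\tau})_{\tau\in\Sigma}$ of integers with $w_\tau=\lambda_{2,\tau}-\lambda_{1,\tau}>0$. It is \emph{positive} if all $\lambda_{1,\tau}\ge0$. The formula $\bigotimes_\tau(\Sym^{w_\tau-1}\otimes\det^{\lambda_{1,\tau}})\circ\tau$ defines representations $W_\lambda$ of $G$ and $\check W_\lambda$ of $\cG$. A \emph{type of weight $\lambda$} is a representation $\sigma=\sigma^\infty\otimes\check W_\lambda$ of $\cG$ on which $\varpi$ acts trivially, with $\sigma^\infty$ smooth and absolutely irreducible. Let $\BL_\sigma$ be the local system on $\BH$ with fibre $\sigma^*$.

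Let $\mathbb V$ be the Tate module of the universal special formal module, tensored with $L$. We twist each $\tau$-component by an unramified character so that $\varpi$ acts trivially. As in \cite[\S9.1]{V1}, the Cauchy formula gives, after extension of scalars,
\begin{equation}\label{eq:dec}
\rH^1_{\et}(\rM^\infty_C,\Sym\mathbb V(1))=\bigoplus_\sigma\rH^1_{\et}(\BH_C,\BL_\sigma(1))\otimes\sigma,
\end{equation}
where $\sigma$ runs over the types of positive weight. \'Etale cohomology always means the cohomology of a lattice with $p$ inverted.

\subsection{\'Etale cohomology of the local system}
\subsubsection{De Rham representations and the objects attached to them}

We call a representation of $\GF$ \emph{regular} if its Sen weights at each $\tau\in\Sigma$ are pairwise distinct. The cyclotomic character $\chi$ has weight $1$.

Let $V$ be two-dimensional and de Rham with Hodge--Tate weights $\lambda$. Put $M=\mathbf D_{\rm pst}(V)[1]$, where $[1]$ multiplies $\varphi$ by $p$. We say that $V$ and $M$ are
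\begin{itemize}
\item \emph{cuspidal} if the Weil--Deligne representation of $M$ is absolutely irreducible;
\item \emph{special} if $N\ne0$;
\item \emph{exceptional} if $M$ is obtained from a special module by replacing $N$ with $0$.
\end{itemize}
In the first two cases the classical correspondences, normalized as in \cite{CDN1,V1}, attach to $M$ smooth irreducible representations $\LL(M)$ of $G$ and $\JL(M)$ of $\cG$. In the third case we use those of the special module. Put
\[
\LL^{\lalg}(V)=\LL(M)\otimes W_\lambda,\qquad\JL^{\lalg}(V)=\JL(M)\otimes\check W_\lambda .
\]
We say that $V$ is \emph{$\varpi$-compatible} if $\varpi$ acts trivially on $\JL^{\lalg}(V)$. This holds after an unramified twist. It only reflects the quotient by $\varpi^{\ZZ}$.

\subsubsection{Main result}

\begin{theo}\label{thm:main}
Let $V$ be a regular, absolutely irreducible $L$-representation of $\GF$ of dimension $\ge2$.
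\begin{enumerate}
\item Suppose that $V$ is two-dimensional and de Rham of positive weight, that it is cuspidal, special or exceptional, and that it is $\varpi$-compatible. Then there is a \emph{non-zero} unitary Banach representation $\Pi(V)$ of $G$ such that, as representations of $G\times\cG$,
\[
\Hom_{\GF}\big(V,\rH^1_{\et}(\rM^\infty_C,\Sym\mathbb V(1))\big)\cong\Pi(V)'\otimes_L\JL^{\lalg}(V).
\]
\item For every other $V$ this space is zero.
\end{enumerate}
\end{theo}

The representation $\Pi(V)$ sees the Hodge filtration, in the following sense.

\begin{theo}\label{thm:norms}
In Theorem \ref{thm:main}(1), suppose that $V$ is cuspidal or special. Then $\Pi(V)$ is the completion of $\LL^{\lalg}(V)$ for a $G$-invariant norm. If $V_1,\dots,V_n$ are pairwise non-isomorphic representations of this kind with the same $M$ and $\lambda$, then $\LL(M)\otimes W_\lambda$ is dense in $\bigoplus_i\Pi(V_i)$. In particular the norm determines $V$.
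\end{theo}

\begin{rema}\leavevmode
\begin{itemize}
\item For $F=\Qp$, Theorem \ref{thm:main} is \cite[Th\'eor\`eme 1.1]{V1}, where $\Pi(V)$ is identified with Colmez's representation. The exceptional representations are counted there among the special ones; see the introduction of \cite{V2}. That proof, and the factorization theorems of \cite{CDN3,V2}, rely on the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\Qp)$.
\item For $F\ne\Qp$, the methods we know of obtain classes from Shimura curves by uniformization \cite{Sch2,LSW}, possibly combined with patching \cite{CEG}. They reach $V$ when it lies on an automorphic component of its deformation ring. We assume nothing about $p$, the size of the weights or the reduction of $V$. Global methods enter only through the Hyodo--Kato cohomology of the tower \cite[Th\'eor\`eme 0.4]{CDN1}.
\item Regularity is needed only in (2). For $F=\Qp$ it is superfluous by \cite{V1}. For $F\neq\Qp$ we do not determine the non-regular representations that occur. We also do not claim that $\Pi(V)$ is irreducible or admissible. In view of \cite{CDN3}, admissibility is not expected for $F\ne\Qp$.
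\end{itemize}
\end{rema}

\subsubsection{Method}

Let $\CU$ be the bundle $V^*(1)\otimes\CO$ on the Fargues--Fontaine curve. Forgetting the Hodge filtration embeds it in a bundle $\CE$ which depends only on $M$ and $\lambda$. The quotient is a sum of $d$ cyclic torsion sheaves $S_\tau$. Hyodo--Kato cohomology supplies classes on $\BH$ with coefficients in $\BL_\sigma\otimes\CE$. We need one which has no pole and is bounded. There are three steps.
\begin{itemize}
\item We embed the Kirillov model of $\LL^{\lalg}(V)$ in the product of the $S_\tau$, placed on $d$ auxiliary copies of the curve.
\item Modulo the mirabolic subgroup, the resulting cohomology is symmetric in the $d+1$ copies. The pole at $\tau$ involves $S_\tau$ twice, so it disappears upon antisymmetrization.
\item The antisymmetrized class has coefficients in a unitary representation of the mirabolic subgroup, so it is bounded. It is non-zero because a Bloch--Kato exponential is injective.
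\end{itemize}
In the special case the Kirillov model is not compactly supported. We remove its tail by adjoining a logarithm to the coefficients.

Symmetric powers and a Fourier kernel are the ingredients of the construction of Drinfeld and Laumon \cite{Dr,Lau}, which Ansch\"utz and Le Bras \cite{AL} study on the Fargues--Fontaine curve for $\ell\ne p$. For $F=\Qp$ our mirabolic representation is modelled on Colmez's $\widetilde D/\widetilde D^+$ and his Kirillov model \cite{Co}. The product of $d$ Lubin--Tate discs is used in \cite{BHHMS}, following Fargues, to construct multivariable $(\varphi,\Gamma)$-modules. The view of \'etale classes as bounded pro-\'etale classes comes from \cite{CDN1}, and the use of opers from \cite{V1}.

\subsection{Plan}

Section \ref{s:tower} describes the tower in coordinates. Section \ref{s:bd} studies bounded classes. Section \ref{s:calc} contains the Hodge-theoretic computations and proves Theorem \ref{thm:main}(2). Section \ref{s:sym} is the symmetrization argument. It is applied to the cuspidal case in Section \ref{s:cusp}, and to the special and exceptional cases in Section \ref{s:spe}. Section \ref{s:end} completes the proofs.

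\section{The tower and the Fargues--Fontaine curve}\label{s:tower}

\subsection{Sheaves on the curve}

For a perfectoid space $T$ over $\FF_p$, let $X_T$ be the relative Fargues--Fontaine curve of $\Qp$, with scalars extended to $L$. For a v-stack $\mathcal X$, let $X_{\mathcal X}$ be the site of pairs formed by a perfectoid $T\to\mathcal X$ and an open subset of $X_T$. Its covers are generated by open covers and v-covers. We write $\rH^i(\mathcal X,\CF)$ for the cohomology of a sheaf on this site.

Our sheaves are successive extensions of vector bundles on the curve and, over $\Spd F$, of vector bundles on the divisor $\infty$ defined by the untilt. On affinoid pairs they are acyclic and have Banach spaces of sections \cite[II.2.1]{FS}. The same holds after a completed tensor product with a Banach space, since that operation is exact. We extend $\wot$ to direct sums term by term. Cohomology can therefore be computed with \v Cech complexes and continuous cochains. For a local system $\BL$, the cohomology of $\BL\otimes\CO$ is the pro-\'etale cohomology of $\BL$ \cite[II.2.5]{FS}.

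A \emph{Galois sheaf} is a $\GF$-equivariant coherent sheaf on $X_{C^\flat}$. We view it on $X_{\Spd F}$ and pull it back to $\BH$ without changing notation. Its torsion is supported on $\infty=\bigsqcup_\tau\infty_\tau$ \cite[Ch.~10]{FF}. The completion of $\CO$ along $\infty_\tau$ is $B_\tau^+=B^+_{\rm dR}\otimes_{F,\tau}L$, and we put $C_\tau=B^+_\tau/t$. For a representation $V$ of $\GF$ we put $\CU_V=V^*(1)\otimes\CO$.

\subsection{Coordinates}

Put $\FF=\FF_{q^2}$ and fix $W(\FF)\subset L$. For $T$ over $\FF$, let $Y_T$ be the usual cover of $X_T$, with diamond $T\times_{\FF}\Spd L$. Let $\CN$ be the bundle of rank $2$ and degree $1$ on the curve of $F$ attached to the formal $\CO_F$-module with $[\varpi](s)=s^{q^2}$.

Let $\cD$ and $\BD$ be the spaces of fibrewise non-zero sections of $\CN$ and of $\det\CN$. They are the adic spectra of $\FF((s^{1/p^\infty}))$ and $\FF((x^{1/p^\infty}))$. Thus $Y_{\cD}$ and $Y_{\BD}$ are perfected punctured open discs over $L$, and $Y$ takes products of these spaces to products. The group $\cG$ acts on $\cD$, with a uniformizer $\varpi_D$ acting by $s\mapsto s^q$. The group $F^\times$ acts on $\BD$, with $\varpi_0=\nrd(\varpi_D)$ acting by $x\mapsto x^q$. Let $F_\infty$ be the completed Lubin--Tate extension for $\varpi_0$.

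Let $\CM$ be the space of pairs $(s,s')$ of sections of $\CN$ such that $x_0=s\wedge s'$ lies in $\BD$. A pair is a map $F^2\otimes\CO\to\CN$, so $G\times\cG$ acts on $\CM$. By Scholze and Weinstein, $\CM$ is the tilt of the completed tower (\cite[6.4.1, 7.2.3]{SW1}, \cite[Lectures 23--24]{SW2}). The actions above are $\FF$-linear. They differ from the $F$-linear actions on the tower by powers of the absolute Frobenius; compare \cite[IX.3]{FS}. Hence
\begin{equation}\label{eq:coord}
X_{\Spd F}=[Y_{\BD}/F^\times],\qquad X_{\BH}=[Y_{\CM}/\cG],\qquad\BL_\sigma\otimes\CO=\sigma^*\otimes\CO,
\end{equation}
and the structure map is $x_0$. A character $\xi$ of $F^\times$ defines a Galois line bundle $\CO_\xi$. Since $G\times\cG$ acts on $x_0$ through $\nrd/\det$, on $X_{\BH}$ we have
\begin{equation}\label{eq:twist}
(\xi\circ\nrd)\otimes\CO=(\xi\circ\det)\otimes\CO_\xi .
\end{equation}

Each $\tau$ maps $Y_T$ to the curve of $F$. Pulling back the tautological sections gives two objects. The first is a nowhere vanishing $\cG$-invariant section $s_\tau$ of $(\Sym^1\circ\tau)\otimes\CO$ on $Y_{\cD}$. The second is a function $t_\tau$ on $Y_{\BD}$ with divisor $\infty_\tau$, such that $a\cdot t_\tau=\tau(a)^{-1}t_\tau$. The matrices $(s_\tau,s'_\tau)$ give a $G\times\cG$-equivariant isomorphism on $Y_{\CM}$,
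\begin{equation}\label{eq:iso}
W_\lambda\otimes\CO[1/t]\cong\check W_\lambda\otimes\CO[1/t].
\end{equation}

Let $P=\{\left(\begin{smallmatrix}1&b\\0&a\end{smallmatrix}\right)\}$ be the mirabolic subgroup, and $P_u=\{n_b\}$ its unipotent radical. The group $P$ acts by $(s,s')\mapsto(s,a^{-1}(s'-bs))$. So a bundle on $[Y_{\cD}/\cG]$ pulls back to a $P$-equivariant bundle on $X_{\BH}$. For $s\in\cD$ the sequence
\begin{equation}\label{eq:kos}
0\to\CO\xrightarrow{\ s\ }\CN\xrightarrow{s\wedge}\det\CN\to0
\end{equation}
is exact. It follows that $(s,x_0)\colon\CM\to\cD\times\BD$ is a $P_u$-torsor.

\section{\'Etale cohomology and bounded classes}\label{s:bd}

\subsection{Bounded cohomology}

The letter $Z$ denotes the affinoid in $\BH$ attached to a finite subtree of the Bruhat--Tits tree. Its preimage in $\CM$ is a rational subset of some $\{|s|^n,|s'|^n\le|x_0|\}$, so it is affinoid perfectoid. Thus $\mathrm R\Gamma(Z,\CF)$ is represented, functorially in $Z$, by a complex of separable Banach spaces in degrees $\ge0$. The \v Cech construction for the affinoids of the edges then represents $\mathrm R\Gamma(\BH,\CF)$ by a complex of Fr\'echet spaces.

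Let $\CF$ be $P$-equivariant. Since $P$ acts properly and cocompactly on the tree, we can give the Banach factors a $P$-invariant family of norms. The cochains of finite supremum norm are those with bounded $P$-orbit. They form a subcomplex, whose cohomology we denote by $\Hb^i(\CF)$. By the open mapping theorem, this construction preserves exact sequences and quasi-isomorphisms of the local complexes. We shall use three properties.
\begin{enumerate}
\item[(B1)] Short exact sequences give long exact sequences. If $\mathrm R\Gamma(Z,\CF)=0$ for all $Z$, then $\Hb^*(\CF)=0$.
\item[(B2)] Suppose that $\CF$ comes from a local system or is a bundle on $\infty$. If $\CF^+$ is a $P$-stable lattice in the corresponding pro-\'etale sheaf, then $\Hb^i(\CF)=\rH^i(\BH,\CF^+)[1/p]$.
\item[(B3)] Let $\widetilde P\to P$ be a surjection with compact kernel, and $\Pi$ a unitary Banach representation of $\widetilde P$. A class in $\rH^1([\BH/\widetilde P],\CF\wot\Pi)$ is represented on $\BH$ by a bounded cocycle.
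\end{enumerate}
For (B2), the complexes $\mathrm R\Gamma(Z,\CF^+)$ serve as unit balls. For (B3), choose local trivializations of the torsor over one edge and translate them to the other edges.

\begin{lemm}\label{lem:desc}
Suppose that $\rH^0(Z,\CF)=0$ for large $Z$. Let $\pi$ be a locally algebraic representation of $P$ of countable dimension. Then
\[
\rH^1([\BH/P],\CF\otimes\pi)=\big(\varprojlim\nolimits_Z\rH^1(Z,\CF)\otimes\pi\big)^P .
\]
\end{lemm}

\begin{proof}
Torsors over large $Z$ have no automorphisms. So they glue, and an invariant class carries a unique action of the abstract group $P$. We check continuity on a compact open subgroup $P_0$ which stabilizes $Z$. Over $Z$ the class is a cocycle $y$ in a complex $K^\bullet$ of separable Banach $P_0$-modules, and $gy-y=db_g$ for a unique $b_g$. The homomorphism $g\mapsto(b_g,g)$ from $P_0$ to $K^0\rtimes P_0$ has closed graph. Both groups are Polish, so it is continuous.
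\end{proof}

The same argument descends $\GF$-invariant classes of degree $1$ from $\BH_C$ to $\BH$, whenever the coefficients have no sections on large $Z_C$.

\begin{lemm}\label{lem:haus}
Suppose that, for all $Z$, the space $\rH^0(Z,\CF)$ and the image of $\rH^1(\BH,\CF)$ in $\rH^1(Z,\CF)$ are finite-dimensional. Then $\rH^1(\BH,\CF)$ is the topological inverse limit of these images. If moreover $\rH^0(\BH,\CF)=0$, then $\Hb^1(\CF)$ injects into the space of $P$-bounded vectors of $\rH^1(\BH,\CF)$.
\end{lemm}

\begin{proof}
By Mittag-Leffler, $\rH^1(\BH,\CF)=\varprojlim\rH^1(Z,\CF)$. The cocycles which become coboundaries over $Z$ form a subspace of finite codimension. It is a continuous image of a Fr\'echet space, hence closed. So $\rH^1(\BH,\CF)$ is Hausdorff, and the open mapping theorem gives the first claim. If $\rH^0=0$, the first differential is a closed embedding. A bounded coboundary is then the coboundary of a bounded cochain.
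\end{proof}

\subsection{A Liouville theorem}

The next two statements are analogues, in low degree, of the primitive comparison theorem of \cite{Sch1}.

\begin{lemm}\label{lem:liou}
Let $X\to\BH_C$ be a connected finite \'etale cover. Then $\CO_C/p^r\to\rH^0(X,\CO^+/p^r)$ is an almost isomorphism for every rational $r>0$.
\end{lemm}

\begin{proof}
Let $Z$ be the affinoid of an edge. The group $\rH^1(Z_C,\widehat\CO)=\Omega^1(Z_C)(-1)$ is Hausdorff, so the torsion of $\rH^1(Z_C,\widehat\CO^+)$ is killed by some $p^c$. Let $f\in\rH^0(\BH_C,\CO^+/p^k)$. Then $p^cf$ lifts to $\CO^+$ over each edge, and so defines a section of $\CO/p^k$ on the standard semistable model. The special fibre of that model is reduced and connected, with proper components. Hence $f$ is constant modulo $p^{k-c}$.

We may assume that $X$ is Galois, of degree $m$. Put $k=c+m$ and let $f\in\rH^0(X,\CO^+/p^k)$. Its characteristic polynomial is constant modulo $p^m$, so $\prod_{i=1}^m(f-a_i)\equiv0\bmod p^m$ with $a_i\in\CO_C$. The open sets $\{|f-a_i|\le|p|\}$ cover $X$, and any two are equal or disjoint. So $f$ is constant modulo $p$.

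Now let $f\in\rH^0(X,\CO^+/p^r)$ with $r\le1$. Choose $j$ with $1\le p^jr<p$. Then $f^{p^{j+k}}$ is a well-defined section of $\CO^+/p^k$, so it is constant modulo $p$. Hence $f$ is constant modulo $p^{\delta r}$, where $\delta=p^{-k-1}$. For any $r$ we can therefore write $f=a+p^{r'}f'$, with $a$ constant, $r'=\delta\min(r,1)$ and $f'\in\rH^0(X,\CO^+/p^{r-r'})$. Iterating proves the lemma.
\end{proof}

\begin{prop}\label{prop:liou}
Let $\BL^+$ be a $\ZZ_p$-local system on $\BH_C$ with no non-zero section. Then $\rH^0(\BH_C,\BL^+\otimes\widehat\CO^+)=0$, and the map
$\rH^1(\BH_C,\BL^+)\otimes_{\ZZ_p}C\to\rH^1(\BH_C,\BL^+\otimes\widehat\CO^+)[1/p]$
is injective.
\end{prop}

\begin{proof}
Let $\mathbb M$ be a local system of finite abelian $p$-groups. Applying Lemma \ref{lem:liou} to a trivializing Galois cover shows that $\rH^0(\mathbb M)\otimes\CO_C\to\rH^0(\mathbb M\otimes\CO^+)$ is an almost isomorphism. Any finite set of classes in $\rH^1(\mathbb M)$ dies in some finite local system $\mathbb M'\supset\mathbb M$. Comparing long exact sequences shows that $\rH^1(\mathbb M)\otimes\CO_C\to\rH^1(\mathbb M\otimes\CO^+)$ is almost injective.

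Take $\mathbb M=\BL^+/p^k$. The groups $\rH^0(\BL^+/p^k)$ have bounded order, which gives the first claim. It also shows that $H=\rH^1(\BL^+)$ has finite torsion and equals $\varprojlim\rH^1(\BL^+/p^k)$. So $H$ is $p$-adically separated. We have $H/p^k\subset\rH^1(\BL^+/p^k)$. If $y\in H\otimes\CO_C$ maps to zero, then $py$ is divisible by every $p^k$, so $y$ is torsion.
\end{proof}

The geometric monodromy group of the tower is $\ker(\nrd)$ \cite{Str}. So $\BL_\sigma$ has no section on $\BH_C$, nor on large $Z_C$, when $\dim\sigma>1$.

\begin{coro}\label{cor:key}
Let $\sigma$ be a type of dimension $>1$, and $V$ any representation of $\GF$.
\begin{enumerate}
\item $\Hb^0(\BL_\sigma\otimes\CF)=0$ for every torsion Galois sheaf $\CF$.
\item $\Hom_{\GF}(V,\rH^1_{\et}(\BH_C,\BL_\sigma(1)))=\Hb^1(\BL_\sigma\otimes\CU_V)$.
\item Let $y$ be an injective homomorphism in this space, and $\CU_V\to\CF$ a non-zero map of Galois sheaves with torsion cokernel. Then the image of $y$ in $\Hb^1(\BL_\sigma\otimes\CF)$ is non-zero.
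\end{enumerate}
\end{coro}

\begin{proof}
Part (1) follows from (B2) and Proposition \ref{prop:liou} by d\'evissage. Part (2) is (B2) together with Galois descent.

For (3), part (1) lets us replace $\CF$ with the image of $\CU_V$. We may then replace it with its restriction to $\infty$. Over $C$, choose a quotient of $\CF$ of length one; it corresponds to an embedding $L\to C$. The image of $y$ in $\rH^1(\BH_C,\BL_\sigma^+\otimes_{\CO_L}\widehat\CO^+)[1/p]$ is then the image under $y$ of a non-zero vector of $V(-1)\otimes_LC$. It is non-zero by Proposition \ref{prop:liou}.
\end{proof}

\section{Cohomology computations}\label{s:calc}

Fix a weight $\lambda$, and put
\[
h_\tau=1-\lambda_{2,\tau},\qquad h'_\tau=1-\lambda_{1,\tau},\qquad S_\tau=t^{h_\tau}B_\tau^+/t^{h'_\tau}B^+_\tau .
\]

\subsection{Sheaves supported at infinity}

\begin{lemm}\label{lem:sen}
Let $\CG=\sigma^*\otimes\CO$, where $\sigma$ is an unramified twist of a type of weight $\lambda$. There are $G$-equivariant vector bundles $\CV_\tau$ and $\CW_\tau$ on $\BH\otimes_{F,\tau}L$ with the following properties.
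\begin{enumerate}
\item If $\CF$ is a semilinear $C_\tau$-representation with neither $h_\tau$ nor $h'_\tau$ as a Sen weight, then $\mathrm R\Gamma(Z,\CG\otimes\CF)=0$.
\item On $Z$, the cohomology of $\CG\otimes S_\tau$ is $\CV_\tau(Z)$ in degrees $0$ and $1$. That of $\CG\otimes C_\tau(h'_\tau)$ is $\CW_\tau(Z)$ in degrees $1$ and $2$. In each case cup product with $\log\chi$ identifies the two groups, and the other groups vanish.
\item The natural map $\CV_\tau(Z)\wot_LB_\tau^+/t^{w_\tau}\to\rH^0(Z_C,\CG\otimes S_\tau)$ is bijective.
\item As a $P_u$-equivariant bundle, $\CV_\tau$ is a successive extension of direct summands of $\CO_{\rM^n}\otimes_{F,\tau}L$, for some $n$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{eq:twist} we may assume that $\sigma$ is a type. The local system $\BL_\sigma$ is de Rham. By \eqref{eq:iso}, the $\tau$-component of its flat bundle is the tensor product of $W_\lambda^*$ with an isotypic multiplicity of $\CO_{\rM^n}\otimes_{F,\tau}L$. The filtration comes from the $\tau$-factor of $W^*_\lambda$ alone, through the tautological line on $\mathbb P^1$. This factor is an oper: the Higgs field is an isomorphism between consecutive graded pieces \cite[\S9.2]{V1}. Let $\CV_\tau$ and $\CW_\tau$ be the kernel and cokernel of the Higgs field. Then (4) is clear.

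The Higgs complex computes cohomology with coefficients in $\widehat\CO$ \cite[\S\S6--7]{Sch1}. So the only non-zero groups over $C$ are
\[
\rH^0(Z_C,\CG\otimes C_\tau)=\CV_\tau(Z)\wot_LC_\tau(-h_\tau),\qquad\rH^1(Z_C,\CG\otimes C_\tau)=\CW_\tau(Z)\wot_LC_\tau(-h'_\tau).
\]
The theorems of Tate and Sen give (1). By (1), the map $S_\tau\to C_\tau(h_\tau)$ induces an isomorphism on cohomology over $Z$, and (2) follows. The map in (3) respects the $t$-adic filtrations. It is bijective onto the $\rH^0$ of each graded piece, so it is bijective.
\end{proof}

\subsection{Vector bundles}

A $(\varphi,N,\GF)$-module $D$ defines a Galois bundle $\CE(D)$ \cite[Ch.~10]{FF}. Put $\CE_\lambda(D)=\CE(D)(-\sum_\tau h_\tau\infty_\tau)$. If $V$ is two-dimensional and de Rham of weight $\lambda$, then $\mathbf D_{\rm pst}(V^*(1))=M^*$. The completion of $\CU_V$ at $\infty_\tau$ is $t^{h_\tau}B^+_\tau\oplus t^{h'_\tau}B^+_\tau$. So there is an exact sequence
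\begin{equation}\label{eq:fund}
0\to\CU_V\to\CE_\lambda(M^*)\to\bigoplus\nolimits_\tau S_\tau\to0 .
\end{equation}
By Lemma \ref{lem:sen}(1), allowing further poles at $\infty$ changes neither the cohomology of $\BL_\sigma\otimes\CE_\lambda(D)$ nor that of $\sigma^{\infty*}\otimes\CE(D)$. With \eqref{eq:iso} this gives isomorphisms, compatible with restriction and with $G$,
\begin{equation}\label{eq:transl}
\rH^i(Z,\BL_\sigma\otimes\CE_\lambda(D))\cong W_\lambda^*\otimes\rH^i(Z,\sigma^{\infty*}\otimes\CE(D)).
\end{equation}

For a type $\sigma$ of weight $\lambda$, let $M_\sigma$ be the cuspidal or special module with $\JL(M_\sigma)=\sigma^\infty$. Put $\pi_\sigma=\LL(M_\sigma)\otimes W_\lambda$, and give $\pi_\sigma^*$ the weak topology. If $\sigma^\infty=\xi\circ\nrd$, put $W_\sigma=W_\lambda\otimes(\xi\circ\det)$, $M_0=\ker N\subset M_\sigma$ and $M_1=M_\sigma/M_0$. For $\xi=1$, Frobenius acts by $1$ on $M_0$ and by $p$ on $M_1$.

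\begin{prop}\label{prop:hk}
Let $M$ be any $(\varphi,N,\GF)$-module, and put $\CF=\BL_\sigma\otimes\CE_\lambda(M^*)$. Then $\CF$ satisfies the finiteness hypothesis of Lemma \ref{lem:haus}. Moreover:
\begin{enumerate}
\item If $M_\sigma$ is cuspidal, then $\rH^0(Z,\CF)=0$ for large $Z$, and $\rH^1(\BH,\CF)=\Hom(M,M_\sigma)\otimes\pi_\sigma^*$ topologically.
\item If $M_\sigma$ is special, then $\rH^0(Z,\CF)=\Hom(M,M_0)\otimes W_\sigma^*$. For some $m$ there is an exact sequence of continuous $G$-maps
\[
0\to(W_\sigma^*)^m\to\rH^1(\BH,\CF)\to\Hom(M,M_1)\otimes\pi_\sigma^* .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:transl} and \eqref{eq:twist} we may assume that $\sigma$ is smooth of level $n$, and trivial in case (2). Let $H^i$ be the multiplicity of $\sigma$ in $\rH^i_{\rm HK}(\rM^n_C)$. In case (1), $H^0=0$ and $H^1=M_\sigma\wot\pi_\sigma^*$ after extension to $\breve{\mathbb Q}_p$. This is \cite[Th\'eor\`eme 0.4]{CDN1}, which holds for every $F$. In case (2), $H^0=M_0$ and $H^1=M_1\wot\St^*$ \cite[\S5]{CDN2}.

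Let $\mathbb B$ be the period sheaf attached to the ring $B$ of Fargues and Fontaine. Bosco \cite[Theorem 4.1]{Bo} identifies the cohomology of $L\eta_t\mathbb B$ on a connected paracompact rigid space $X$ over $C$ with $(\mathrm R\Gamma_{\rm HK}(X)\wot B_{\log})^{N=0}$. In particular $\rH^0(X,\mathbb B)=B$. For a Stein curve we also get a natural map
\[
(\rH^1_{\rm HK}(X)\wot B_{\log})^{N=0}\to\rH^1(X,\mathbb B)
\]
whose kernel and cokernel are killed by a power of $t$.

We have seen that we may allow poles at $\infty$. We now use inflation--restriction for $\GF\times\varphi^{\ZZ}$, and the equality $B_{\log}[1/t]^{\mathscr G_K}=K_0$ for $K/F$ finite. They give $\rH^0(\BH,\CF)=\Hom(M,H^0)$ and an exact sequence
\[
0\to\rH^1(\Spd F,\CE(M^*\otimes H^0))\to\rH^1(\BH,\CF)\to\Hom(M,H^1).
\]
The first term is finite-dimensional \cite{Liu}. When $H^0=0$ the last map is onto, by the descent argument of Lemma \ref{lem:desc}. The computation of $\rH^0$ applies equally to $Z$. That of $\rH^1$ applies to a wide open neighbourhood of $Z$, whose preimage in $\rM^n_C$ has finite-dimensional Hyodo--Kato cohomology. This gives the finiteness and continuity assertions.
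\end{proof}

\subsection{Exclusivity}

\begin{prop}\label{prop:excl}
Let $V$ be regular and absolutely irreducible of dimension $\ge2$. Let $\sigma$ be a type of weight $\lambda$, not necessarily positive. Suppose that $V$ embeds in $\rH^1_{\et}(\BH_C,\BL_\sigma(1))$. Then $V$ is two-dimensional and de Rham of weight $\lambda$. It is cuspidal, special or exceptional, and $\sigma\cong\JL^{\lalg}(V)$.
\end{prop}

\begin{proof}
We have $\dim\sigma>1$, because $\GF$ acts trivially on $\rH^1_{\et}(\BH_C,\Qp(1))$ \cite[Proposition 0.1]{CDN1}. Let $y\in\Hb^1(\BL_\sigma\otimes\CU_V)$ be the embedding.

\emph{The weights.} By Corollary \ref{cor:key}(3), Lemma \ref{lem:sen}(1) and (B1), the Sen weights of $V^*(1)$ at $\tau$ lie in $\{h_\tau,h'_\tau\}$. Since $V$ is regular, it is two-dimensional and Hodge--Tate of weight $\lambda$.

\emph{The de Rham property.} Fix $\tau$ and write $h,h'$ for $h_\tau,h'_\tau$. By Tate's theorem, the completion of $\CU_V$ at $\infty_\tau$ is an extension of $t^{h'}B^+_\tau$ by $t^hB_\tau^+$. Its class is $c\log\chi$ for some $c\in L$, and we must show that $c=0$.

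Let $\eta\ne0$ be the image of $y$ in $\Hb^1(\BL_\sigma\otimes C_\tau(h'))$. By Lemma \ref{lem:sen}(2), $\eta$ is a non-zero section of $\CW_\tau$. Since it lifts through the extension, $c\log\chi\cup\eta$ dies under the first map of
\[
0\to C_\tau(h')\to t^hB_\tau^+/t^{h'+1}B^+_\tau\to S_\tau\to0 .
\]
So it is the boundary of a class in $\Hb^1(\BL_\sigma\otimes S_\tau)$. The restrictions of that class to the affinoids form a bounded section of $\CV_\tau$. This section is zero by Corollary \ref{cor:key}(1). Hence $c\eta=0$, and $c=0$.

\emph{The module $M$.} Let $M'\subset M$ be an absolutely irreducible submodule. By Corollary \ref{cor:key}(3), $\Hb^1(\BL_\sigma\otimes\CE_\lambda(M'^*))\ne0$. When $M_\sigma$ is special, $W_\sigma^*$ has no non-zero bounded vector, since it is irreducible of dimension $>1$. (Boundedness under $P$ and under $G$ agree, by the Iwasawa decomposition.) So Lemma \ref{lem:haus} and Proposition \ref{prop:hk} show that $M'$ is a constituent of $M_\sigma$.

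If $M_\sigma$ is cuspidal, this gives $M\cong M_\sigma$. Suppose that it is special. Both $M$ and $M_\sigma$ have mean slope $1-\frac1{2d}\sum_\tau(\lambda_{1,\tau}+\lambda_{2,\tau})$: the first by weak admissibility, the second because $\varpi$ acts trivially on $\sigma$. They share one slope, hence both. If $N=0$ on $M$, both slope summands are submodules, so $M\cong M_0\oplus M_1$. If $N\neq0$, then $\ker N\cong M_0$, so $M\cong M_\sigma$.
\end{proof}

\section{Symmetrization}\label{s:sym}

\subsection{Statement}

Let $\kappa$ be the kernel of the map from the smooth Steinberg representation $\St$ to its $P_u$-coinvariants. It is an absolutely irreducible representation of $P$. Every smooth representation of $P$ with zero $P_u$-coinvariants is a direct sum of copies of $\kappa$. Every absolutely irreducible cuspidal representation of $G$ restricts to $\kappa$ \cite[\S5]{BZ}. Put $\pi=\kappa\otimes W_\lambda$.

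Let $A$ be $L$ or $L[\epsilon]/\epsilon^2$; the second case serves only for exceptional representations. We fix the following data.
\begin{itemize}
\item A bundle $\CG$ on $[Y_{\cD}/\cG]$ which is a successive extension of bundles as in Lemma \ref{lem:sen}.
\item A representation $U$ of $\GF$ on a finite free $A$-module, with $\CU=U\otimes_L\CO$.
\item An $A$-linear exact sequence of Galois sheaves $0\to\CU\to\CE\to\bigoplus_\tau A\otimes S_\tau\to0$, with $\CE$ locally free over $A\otimes\CO$.
\end{itemize}

\begin{theo}\label{thm:sym}
Let $c\in\rH^1([\BH/P],\CG\otimes\CE\otimes\pi)$. There is a linear map $\zeta\colon\pi\to A$, non-zero modulo the maximal ideal of $A$, such that $\zeta(c)\in\rH^1(\BH,\CG\otimes\CE)$ lies in the image of $\Hb^1(\CG\otimes\CU)$.
\end{theo}

In this section we identify $\Sigma$ with $\{1,\dots,d\}$. We write $S_i$ for $A\otimes S_i$ and put $S=\bigoplus_iS_i$. Tensor products of $A$-modules are taken over $A$.

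\subsection{A symmetric line bundle}

We base change $\BD^d$ and $\cD\times\BD^{d+1}$ to $\overline\FF_p$. On rings of functions on $Y$, this is the completed tensor product with $L'=W(\overline\FF_p)\otimes_{W(\FF)}L$. All our groups act trivially on $L'$.

Over $\overline\FF_p$, fix an isomorphism of $(\det\CN)^d$ with the pull-back of $\CO(1)$ from the curve of $\Qp$. Its sections over $\mathrm{Spa}(R,R^+)$ are then $F\otimes_{\Qp}\log[1+R^{\circ\circ}]$. For such a section $\psi$, put
\[
e(\psi)=[\varepsilon]\in W(R^+)^\times,\qquad\text{where }\log[\varepsilon]=\mathrm{Tr}_{F/\Qp}\psi .
\]
The map $e$ is a homomorphism. On $\BD^d$ we take $\psi=x_1\cdots x_d$. For $b\in F$ we then have
\begin{equation}\label{eq:log}
\log e(b\psi)=\sum\nolimits_\tau\tau(b)\psi_\tau,\qquad\psi_\tau\in L'^\times\cdot t_\tau(x_1)\cdots t_\tau(x_d).
\end{equation}

Over $\cD\times\BD^{d+1}$, consider the sections $u$ of $\CN\otimes(\det\CN)^d$ such that
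\[
s\wedge u=x_0x_1\cdots x_d .
\]
By \eqref{eq:kos} they form a torsor under the sections of $(\det\CN)^d$. This torsor is trivial over every affinoid perfectoid, because a line bundle of positive degree has no $\rH^1$ there \cite[II.2.5]{FS}. The functions $f$ of $u$ such that $f(u-s\psi')=e(\psi')f(u)$ for all $\psi'$ form a line bundle $\CL$ on $Y_{\cD}\times Y_{\BD}^{d+1}$. Put
\[
\mathbf G=\{(g,a_0,\dots,a_d)\in\cG\times(F^\times)^{d+1}:\nrd(g)=a_0\cdots a_d\}.
\]
This group acts on the torsor by $u\mapsto gu$, and $\mathfrak S_{d+1}$ acts by permuting the $x_i$ and fixing $u$. So $\CL$ is $\mathbf G\rtimes\mathfrak S_{d+1}$-equivariant.

\subsection{Two descriptions of one complex}

Write $\mathbf G=\mathbf G^0\rtimes\Lambda$, where $\mathbf G^0$ is the maximal compact subgroup and $\Lambda=\{(\varpi_D^{\sum n_i},\varpi_0^{n_0},\dots,\varpi_0^{n_d})\}\cong\ZZ^{d+1}$.

Choose a circle in $Y_{\BD}$ which avoids $\infty$. Its translates under $\varpi_0^{\ZZ}$ cut $Y_{\BD}$ into closed annuli, one of which we call the base annulus. Cut $Y_{\cD}$ in the same way using $\varpi_D$. A \emph{box} is a product of such annuli and circles. The direct sum of the sections of a sheaf over all boxes is a complex. It is graded by the number of circles and has the \v Cech differential.

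Let each of $\CF_0,\dots,\CF_d$ be one of $\CU$, $\CE$, $S_i$, $S$. Put
\[
\CC(\CF_0,\dots,\CF_d)=\Big(\bigoplus_{\text{boxes }\Omega}C^\bullet_{\rm cont}\big(\mathbf G^0,\Gamma(\Omega,\CL\otimes(\CG\boxtimes\CF_0\boxtimes\dots\boxtimes\CF_d))\big)\Big)_\Lambda .
\]
This complex is exact in each argument, since $\Lambda$ permutes the boxes freely. The group $\mathfrak S_{d+1}$ acts by permuting the arguments.

Next let $\Lambda'=\{(\varpi_0^{n_1},\dots,\varpi_0^{n_d}):\sum n_i=0\}$, and put
\[
\CP(\CF_1,\dots,\CF_d)=\Big(\bigoplus_{\text{boxes }\Omega\subset Y_{\BD}^d}\Gamma(\Omega,\CF_1\boxtimes\dots\boxtimes\CF_d)\Big)_{\Lambda'},\qquad\widetilde P=P_u\rtimes\big((F^\times)^d/\Lambda'\big).
\]
The product map gives a surjection $\widetilde P\to P$ with compact kernel. The group $\widetilde P$ acts on $\CP$: the torus acts through $\BD^d$, and $n_b$ multiplies by $e(b\psi)$. Each term of $\CP$ is a direct sum of Banach spaces stable under $P_u\rtimes(\CO_F^\times)^d$. This group acts boundedly, because $e$ takes values in $W(R^+)^\times$. The quotient $\ZZ$ of $\widetilde P$ permutes the summands freely, with finitely many orbits. So \emph{each term of $\CP$ has a $\widetilde P$-invariant norm}, the supremum of norms on its summands.

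\begin{lemm}\label{lem:two}
The complex $\CC(\CF_0,\dots,\CF_d)$ computes, functorially in the $\CF_i$, the cohomology of $[\BH/\widetilde P]$ with coefficients in $\CG\otimes\CF_0\wot\CP(\CF_1,\dots,\CF_d)$.
\end{lemm}

\begin{proof}
The map $\CM\to\cD\times\BD$ is a $P_u$-torsor, and $\cG\times(F^\times)^d\cong\mathbf G$. So \eqref{eq:coord} presents $X_{[\BH/\widetilde P]}$ as the quotient of $Y_{\cD}\times Y_{\BD}$ by $\mathbf G/\Lambda'$.

On $\CM\times\BD^d$ the torsor defining $\CL$ has the section $u=s'\psi$. This section is $\mathbf G$-equivariant, and $n_b$ sends it to $u-bs\psi$. So a $P_u$-equivariant function on $Y_{\CM}$ with values in $\CP$ is the same as a section twisted by $\CL$. Since $\CL$ is trivial on each box, the descended sheaf is acyclic on the boxes of $Y_{\cD}\times Y_{\BD}$.

We compute cohomology with these boxes. They are quasi-compact, so sections commute with the direct sum in $\CP$. There are finitely many of them modulo the free action of $\Lambda/\Lambda'$. So the invariants of the product over the boxes equal the coinvariants of the direct sum.
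\end{proof}

\subsection{The Kirillov model}

The complex $\CK=\CP(S_1,\dots,S_d)$ is concentrated in degree $0$. It is a sum $\bigoplus_{n\in\ZZ}\CK_n$, where $\CK_0$ comes from the base annuli.

Let $k_i$ be the class of $\prod_\tau t_\tau^{h_\tau}$ in $S_i$. It generates $S_i$ on all of $Y_{\BD}$, and $F^\times$ acts on it by $\omega=\prod_\tau\tau^{\lambda_{2,\tau}-1}$. This character does not depend on $i$. So $k_1\boxtimes\dots\boxtimes k_d$ is $\Lambda'$-invariant and defines elements $\mathbf k_n\in\CK_n$. We have $\CK_n=(A\otimes R_n)\mathbf k_n$, where $R_n$ is the ring of functions on the relevant box modulo the elements $t_i(x_i)^{w_i}$.

\begin{lemm}\label{lem:kir}
\begin{enumerate}
\item The vector $\mathbf k_0$ lies in the sum of the images of the $\widetilde P$-maps $\pi\to\CK$.
\item The group $P_u$ has no non-zero invariant in $\CV_\tau(\BH)\wot\CK_n$.
\end{enumerate}
\end{lemm}

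\begin{proof}
In $R_n$ we have $\psi_\tau^{w_\tau}=0$. Write
\[
e(b\psi)=\theta(b)\exp\big(\textstyle\sum_\tau\tau(b)\psi_\tau\big).
\]
By \eqref{eq:log}, the continuous character $\theta\colon F\to R_n^\times$ has logarithm zero, so it is locally constant.

The character $\theta$ is non-trivial at every point of the Berkovich spectrum of $R_n$. Indeed $\psi\neq0$ at such a point, so $e(b\psi)=[\varepsilon]$ with $\varepsilon\ne1$ for some $b$. The value of $\theta(b/p^m)$ is then $(\varepsilon^{1/p^m})^\sharp$, which differs from $1$ for some $m$. So the elements $\theta(b)-1$ generate the unit ideal. The average of $\theta$ over a large compact subgroup of $F$ is therefore zero.

(1) Let $n_b$ act on $\bigoplus R_n$ by $\theta(b)$, and let $\kappa'$ be the $L$-span of the $\widetilde P$-translates of $1\in R_0$. The kernel of $\widetilde P\to P$ fixes $\psi$. So $\kappa'$ is a smooth representation of $P$ with zero $P_u$-coinvariants, hence a sum of copies of $\kappa$.

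As a representation of $P$, $W_\lambda$ is $\omega\otimes L[y_\tau]/(y_\tau^{w_\tau})_\tau$. Here $n_b$ acts by $\exp(\sum\tau(b)y_\tau)$, and $\mathrm{diag}(1,a)$ sends $y_\tau$ to $\tau(a)^{-1}y_\tau$. The map $f\otimes Q(y_\tau)\mapsto fQ(\psi_\tau)\mathbf k_n$, for $f\in\kappa'\cap R_n$, is thus a $\widetilde P$-map $\kappa'\otimes W_\lambda\to\CK$. Its image contains $\mathbf k_0$.

(2) Filter $\CK_n$ by the powers of the ideal $(t_i(x_i))_i$, and use Lemma \ref{lem:sen}(4). We are reduced to an invariant function on $\rM^m$ with values in a Banach space on which $P_u$ acts through $\theta$. Such a function is fixed under translation by an open subgroup of $P_u$. Its derivative therefore vanishes, and it is locally constant. As $P_u$ acts trivially on the geometric components, its values are fixed by $\theta$. So they are zero.
\end{proof}

\subsection{The polar parts are symmetric}

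\begin{lemm}\label{lem:swap}
The transposition $(0\,i)$ acts trivially on $\rH^1\CC(S_i,S_1,\dots,S_d)$.
\end{lemm}

\begin{proof}
Let $B_i$ be the ring of functions on the base annulus modulo $t_i^{w_i}$. It is the ring of $\mathscr G_{F_\infty}$-invariants of $B^+_i/t^{w_i}$. We identify the annuli by means of $\varpi_0^{\ZZ}$. Then $\CK$ is a $B_i$-module through the variable $x_i$, and each $\CK_n$ is of the form $B_i\wot(\text{Banach space})$. Over $\BH_{F_\infty}$, the sheaf $\CF=\CG\otimes S_i$ is a $B_i$-module through $x_0$. Consider the restriction to the diagonal,
\[
\delta\colon\mathrm R\Gamma([\BH/\widetilde P],\CF\wot\CK)\to\mathrm R\Gamma([\BH_{F_\infty}/P_u\rtimes\varpi_0^{\ZZ}],\CF\wot_{B_i}\CK).
\]

In the description of Lemma \ref{lem:two}, $\delta$ restricts cochains from $\mathbf G^0$ to $\ker(\nrd)$. It then applies $S_i\wot S_i\to S_i\otimes_{B_i}S_i$ in the variables $x_0$ and $x_i$. Modulo $\Lambda$, we may take the base annulus in all the variables $x_j$. On such a box $\CL$ has a symmetric trivialization, obtained by averaging a section $u$. Since $S_i$ is free of rank one over $A\otimes B_i$, the transposition acts as the identity on the target of $\delta$. So it suffices to prove that $\delta$ is injective on $\rH^1$.

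We prove this together with the vanishing of $\rH^0$ of the target. By the five lemma, we may then assume that $\CG$ is as in Lemma \ref{lem:sen}. By parts (2) and (3) of that lemma, the three spaces
\[
\rH^0(Z,\CF\wot\CK),\qquad\rH^1(Z,\CF\wot\CK),\qquad\rH^0(Z_{F_\infty},\CF\wot_{B_i}\CK)
\]
all equal $\CV_i(Z)\wot\CK$, and $\delta$ identifies the first with the third. By Lemma \ref{lem:kir}(2), their inverse limit over $Z$ has no $P_u$-invariants. In particular $\rH^0$ of the target vanishes.

Let $\mathscr T$ be a $\widetilde P$-equivariant torsor under $\CF\wot\CK$. Its classes over the affinoids form a $P_u$-invariant element of this limit, so $\mathscr T(Z)\ne\emptyset$ for all $Z$. The map $\mathscr T(Z)\to(\delta\mathscr T)(Z_{F_\infty})$ is a map of torsors under the same group, so it is bijective. If $\delta\mathscr T$ is trivial, then $\mathscr T$ therefore has a $P_u$-invariant global section. This section is unique. As $P_u$ is normal in $\widetilde P$, it is $\widetilde P$-invariant. So $\mathscr T$ is trivial.
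\end{proof}

\subsection{A unitary representation of the mirabolic subgroup}

Let $\CR=[\CE\to S]$, placed in degrees $0$ and $1$; it is a resolution of $\CU$. Since $S$ vanishes on the circles, the total complex $\CP(\CR,\dots,\CR)$ lies in degrees $\le d$. Let $\Pi$ be the separated completion of its $\rH^d$ for the quotient seminorm. It is a unitary Banach representation of $\widetilde P$. It has a commuting action of $\mathfrak S_d$, defined with the Koszul signs. The space $\CK$ is a summand of the term of degree $d$. Let $\jmath\colon\CK\to\Pi$ be the natural map followed by $\sum_{w\in\mathfrak S_d}w$.

\begin{lemm}\label{lem:nz}
There is a continuous $A$-linear map $\zeta\colon\Pi\to A$ with $\zeta(\jmath\,\mathbf k_0)=1$.
\end{lemm}

\begin{proof}
The $\omega$-eigenspace of $\CO_F^\times$ in $\CE(Y_{\BD})$ is finite-dimensional, since it lies in $\mathbf D_{\rm cris}$ of a twist of $U$. Choose $\alpha\in\CO_L^\times$ which is not an eigenvalue of $\varpi_0$ on it.

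Take the complex of annuli and circles of $\CR$ in one variable, and divide it by $\varpi_0-\alpha$. The quotient map is bounded, because $\alpha$ is a unit. The quotient is a two-term Banach complex. It computes $\mathrm R\Gamma(\mathscr G_{F_\infty},U')$ for an unramified twist $U'$ of $U$. Its $\rH^1$ is Hausdorff, since the $1$-coboundaries of a finite-dimensional representation form a finite-dimensional space.

Let $[k_j]\in\rH^1(\mathscr G_{F_\infty},U')$ be the class of the restriction of $k_j$ to the base annulus. These $d$ classes are linearly independent over $A$. Indeed, a relation gives a section of $\CE$ on $Y_{\BD}$, with $\varpi_0=\alpha$, whose image in $S$ is a non-zero $\omega$-eigenvector of $\CO_F^\times$. Together with $\rH^0(\mathscr G_{F_\infty},U')$, this section spans a finite-dimensional representation of $\CO_F^\times$ with quotient $\omega$. As the group is abelian, that representation contains an $\omega$-eigenvector. This contradicts the choice of $\alpha$.

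The ring $A$ is self-dual. So the Hahn--Banach theorem gives continuous $A$-linear forms $\zeta_i$ on $\rH^1(\mathscr G_{F_\infty},U')$ with $\zeta_i([k_j])=\delta_{ij}$. Let $\zeta$ be the tensor product of $\zeta_1,\dots,\zeta_d$ with a continuous retraction $L'\to L$. It is bounded and kills coboundaries. It is $\Lambda'$-invariant, because the same $\alpha$ is used in each variable. Finally $\zeta(\jmath\,\mathbf k_0)=\det(\zeta_i([k_j]))=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sym}}

By Lemmas \ref{lem:kir}(1) and \ref{lem:nz}, there is a $\widetilde P$-map $\pi\to\CK$ whose composite with $\zeta\circ\jmath$ is non-zero modulo the maximal ideal of $A$. By means of this map and Lemma \ref{lem:two}, we regard $c$ as an element of $\rH^1\CC(\CE,S_1,\dots,S_d)$.

In the total complex $\CC(\CR,\dots,\CR)$, consider the terms in which $\CE$ occurs at most once. They form an $\mathfrak S_{d+1}$-stable subcomplex $[\mathcal Q\xrightarrow{\partial}\mathcal Q'][-d]$, where
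\[
\mathcal Q=\bigoplus_{j=0}^d\CC(S,\dots,S,\underset{j}{\CE},S,\dots,S),\qquad\mathcal Q'=\CC(S,\dots,S).
\]
Since $S$ lies in degree $1$, the action on $\mathcal Q'$ is the permutation action multiplied by the sign.

We have $\partial c=\sum_io_i$ with $o_i\in\rH^1\CC(S_i,S_1,\dots,S_d)$. By Lemma \ref{lem:swap}, the transposition $(0\,i)$ sends $o_i$ to $-o_i$ in $\rH^1\mathcal Q'$. Hence
\[
\partial\Big(\sum_{w\in\mathfrak S_{d+1}}wc\Big)=\sum_i\sum_{w\in\mathfrak S_{d+1}}wo_i=0 .
\]
So $\sum_wwc$ lifts to the cohomology of the subcomplex. This gives a class
\[
\widetilde c\in\rH^{d+1}\CC(\CR,\CR,\dots,\CR)=\rH^{d+1}\CC(\CU,\CR,\dots,\CR).
\]
Apply Lemma \ref{lem:two} and the map $\CP(\CR,\dots,\CR)\to\Pi[-d]$. We obtain a class $c'\in\rH^1([\BH/\widetilde P],\CG\otimes\CU\wot\Pi)$.

The projection $\CR\to\CE$ in the variable $x_0$ kills $\mathcal Q'$ and all summands of $\mathcal Q$ with $j\neq0$. So it sends $\widetilde c$ to the class of $\sum_{w\in\mathfrak S_d}wc$. Thus the image of $c'$ with coefficients in $\CG\otimes\CE\wot\Pi$ is $\pm\jmath(c)$. By (B3), applying $\zeta$ to $c'$ gives a class in $\Hb^1(\CG\otimes\CU)$. Its image in $\rH^1(\BH,\CG\otimes\CE)$ is $\pm(\zeta\circ\jmath)(c)$. \qed

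\section{The cuspidal case}\label{s:cusp}

From now on $V$ is as in Theorem \ref{thm:main}(1), and $\sigma=\JL^{\lalg}(V)$.

\begin{prop}\label{prop:cusp}
If $V$ is cuspidal, then $\Hb^1(\BL_\sigma\otimes\CU_V)\ne0$.
\end{prop}

\begin{proof}
Put $\CF=\BL_\sigma\otimes\CE_\lambda(M^*)$. By Proposition \ref{prop:hk}(1), $\rH^1(\BH,\CF)=\pi_\sigma^*$, and each restriction map to $\rH^1(Z,\CF)$ is continuous of finite rank. These maps form an invariant element of $\varprojlim\rH^1(Z,\CF)\otimes\pi_\sigma$. We have $\pi_\sigma|_P\cong\pi$. So Lemma \ref{lem:desc} gives a class $c\in\rH^1([\BH/P],\CF\otimes\pi)$ with $\zeta(c)=\zeta$ for all $\zeta\in\pi^*$. Now apply Theorem \ref{thm:sym} with $A=L$, $\CG=\sigma^*\otimes\CO$ and the sequence \eqref{eq:fund}.
\end{proof}

\section{The special case}\label{s:spe}

Let $V$ be special or exceptional. Then $\dim\sigma>1$. Indeed, if all $w_\tau$ were $1$, the submodule $M_0$ would be weakly admissible and $V$ would be reducible.

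The natural class on $\BH$ now has coefficients in $\St$, whereas Theorem \ref{thm:sym} requires coefficients in $\kappa$. We enlarge $\CG$ to absorb the difference.

\subsection{Adjoining a logarithm}

Let $g\in\cG$ have reduced norm of valuation $v$. Then $g^*s/s^{q^v}$ is a unit of $\FF[[s^{1/p^\infty}]]$. So $\log[g^*s/s^{q^v}]$ is a function on $Y_{\cD}$, where $\log$ is taken to vanish on roots of unity. The rule
\[
g^*\ell=q^v\ell+\log[g^*s/s^{q^v}]
\]
makes $\Log=\CO\oplus\CO\ell$ a bundle on $[Y_{\cD}/\cG]$; the symbol $\ell$ stands for $\log[s]$. It sits in an exact sequence
\begin{equation}\label{eq:Log}
0\to\CO\to\Log\to|\nrd|\otimes\CO\to0,\qquad|\varpi|=q^{-1}.
\end{equation}

Let $\CO(1)$ be the Galois bundle whose sections are $L\otimes B^{\varphi=p}$. Put $\CT=\CE(M_{\mathbf 1}^*)$, where $\mathbf 1$ is the trivial type. It is a non-split extension of $\CO$ by $\CO(1)$.

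\begin{lemm}\label{lem:tail}
We have $\rH^0(Z,\Log\otimes\CT)=0$ for large $Z$. There is a $P$-equivariant injection $\kappa^*\to\varprojlim_Z\rH^1(Z,\Log\otimes\CT)$ whose components are continuous of finite rank.
\end{lemm}

\begin{proof}
Consider the pro-\'etale sheaf $\overline\CO{}^\times=\widehat\CO^\times/(1+\widehat\CO^{\circ\circ})=\CO^{\flat\times}/(1+\CO^{\flat\circ\circ})$. Its second description gives a boundary map $\beta\colon\rH^0(Z,\overline\CO{}^\times)\to\rH^1(Z,\CO(1))$. For a unit $f$ on $Z$, $\beta(f)$ is the image of its Kummer class under $t\colon\Qp(1)\to\CO(1)$. By the definition of $B_{\log}$, the class of $\CT$ is a non-zero multiple of $\beta(p)$.

Let $\St_Z\subset\St$ be the image of the functions which are constant on each hole of $Z$. Residues identify $L\otimes\CO(Z)^\times/F^\times(1+\CO(Z)^{\circ\circ})$ with $\St_Z^*$ (cf.\ \cite[Corollaire 1.2]{CDN1}). So $\beta$ induces a $G$-equivariant family of maps
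\[
\beta_Z\colon\St_Z^*\to\rH^1(Z,\CT).
\]
These maps are injective. Indeed, an element of the kernel gives a relation $\sum a_i\beta(f_i)=0$ in $\rH^1(Z,\CO(1))$, with $p$ among the $f_i$. The corresponding combination of Kummer classes is then the boundary of a function $f$, in the sequence $0\to\Qp(1)\to\mathbb B^{\varphi=p}\to\widehat\CO\to0$. Applying $\mathrm{dlog}$ gives $\sum a_i\,\mathrm{dlog}f_i=\pm df$, so all residues vanish.

Forget the action of $P$ for a moment. Then \eqref{eq:Log} is an extension of $\CO(-1)$ by $\CO$ on $X_{\BH}$. Its class is a non-zero multiple of $\beta(s^{q^2-1})$, where $s^{q^2-1}\in\rH^0(\BH,\overline\CO{}^\times)$. Over $Z$, approximate $s^\sharp$ by a unit at finite level and take the norm of that unit. This shows that some power of $s$ agrees in $\overline\CO{}^\times$ with a unit on $Z$. So the image of the class of $\Log$ in $\rH^1(Z,\CT)$ is $\beta_Z(\mu)$ for a unique $\mu\in\St^*$, independent of $Z$.

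The form $\mu$ is $P_u$-invariant because $s$ is. It is non-zero, since otherwise $|s^\sharp|$ would be constant on $\BH$, whereas $\CM\to\cD\times\BD$ is onto. Hence $\ker\mu=\kappa$.

We have $\rH^0(Z,\CT)=0$ and $\rH^0(Z,\CT(-1))=L$. So there is an exact sequence
\[
0\to\rH^0(Z,\Log\otimes\CT)\to L\xrightarrow{\ \beta_Z(\mu)\ }\rH^1(Z,\CT)\to\rH^1(Z,\Log\otimes\CT).
\]
Both assertions follow, since $\St^*/L\mu=\kappa^*$.
\end{proof}

\subsection{Removing the logarithm}

\begin{lemm}\label{lem:neg}
We have $\Hb^1(|\nrd|\otimes\sigma^*\otimes\CU_V)=0$.
\end{lemm}

\begin{proof}
Fix $\tau$, and let $\lambda'$ be obtained from $\lambda$ by subtracting $2d$ from $\lambda_{1,\tau}$. Put $\sigma'=|\nrd|^{-1}\sigma^\infty\otimes\check W_{\lambda'}$. The $\tau$-factor of $\check W^*_\lambda$ is $\Sym^{w_\tau-1}\otimes\det^{1-\lambda_{2,\tau}}$. So multiplication by $s_\tau^{2d}$ gives an exact sequence of bundles on $[Y_{\cD}/\cG]$,
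\[
0\to|\nrd|\otimes\sigma^*\otimes\CO\to\sigma'^*\otimes\CO\to\CG'\to0 .
\]

The element $\varpi$ acts on $\sigma'^*$ by the unit $q^{-2}\tau(\varpi)^{2d}$. So $\sigma'$ is a unitary unramified twist of a type of weight $\lambda'\ne\lambda$. By \eqref{eq:twist} we can move this twist to $V$. Proposition \ref{prop:excl} and Corollary \ref{cor:key}(2) then give $\Hb^1(\sigma'^*\otimes\CU_V)=0$.

It remains to see that $\Hb^0(\CG'\otimes\CU_V)=0$. Filter each symmetric power by the powers of the corresponding $s_{\tau'}$. This exhibits $\CG'$ as a successive extension of bundles $(\xi\circ\nrd)\otimes\CO$. By \eqref{eq:twist} and the equality $\rH^0(\BH_C,\mathbb B)=B$,
\[
\rH^0(\BH,(\xi\circ\nrd)\otimes\CU_V)=(\xi\circ\det)\otimes\rH^0(\Spd F,\CO_\xi\otimes\CU_V).
\]
If $\xi$ is unitary, this space is zero, because $V$ is irreducible of dimension $2$. If $\xi$ is not unitary, it has no non-zero $P$-bounded vector.
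\end{proof}

\subsection{Existence of classes}

\begin{prop}\label{prop:spe}
If $V$ is special or exceptional, then $\Hb^1(\BL_\sigma\otimes\CU_V)\ne0$.
\end{prop}

\begin{proof}
Put $\CG=\Log\otimes\sigma^*$. By d\'evissage, \eqref{eq:transl} remains true with $\Log$ inserted on both sides. By \eqref{eq:twist}, $\sigma^{\infty*}\otimes\CE(M_\sigma^*)$ is the twist of $\CT$ by a smooth character of $G$. Such a twist does not change $\kappa$. So Lemmas \ref{lem:tail} and \ref{lem:desc} give a class
\[
c\in\rH^1([\BH/P],\CG\otimes\CE_\lambda(M_\sigma^*)\otimes\pi)
\]
with $\zeta(c)\ne0$ for every non-zero $\zeta\in\pi^*$. We claim that $\Hb^1(\CG\otimes\CU_V)\ne0$. If $V$ is special, this follows from Theorem \ref{thm:sym} with $A=L$.

Suppose that $V$ is exceptional, so that $M=M_0\oplus M_1$. Take $A=L[\epsilon]/\epsilon^2$. Give $\widetilde M=A\otimes M$ the monodromy $\epsilon N_{M_\sigma}$ and the filtration extended from $M$. It is an extension of $M$ by $M$, hence weakly admissible. By \cite{CF} it defines a self-extension $\widetilde V$ of $V$, free over $A$. The sequence \eqref{eq:fund} holds for $\widetilde V$ with $A\otimes S_\tau$ in place of $S_\tau$. As $(\varphi,N,\GF)$-modules over $L$,
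\[
\widetilde M^*=(M_0^*\oplus\epsilon M_1^*)\oplus M_1^*\oplus\epsilon M_0^* ,
\]
and the first summand is $M_\sigma^*$. We push $c$ into this summand and apply Theorem \ref{thm:sym}. We get $\zeta=\zeta_0+\epsilon\zeta_1$ with $\zeta_0\ne0$. The component of $\zeta(c)$ in the first summand is $\zeta_0(c)\ne0$. So $\Hb^1(\CG\otimes\CU_{\widetilde V})\ne0$, and the claim follows by d\'evissage.

By \eqref{eq:Log} and Lemma \ref{lem:neg}, $\Hb^1(\BL_\sigma\otimes\CU_V)$ surjects onto $\Hb^1(\CG\otimes\CU_V)$. So it is non-zero.
\end{proof}

\section{End of the proof}\label{s:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) follows from \eqref{eq:dec} and Proposition \ref{prop:excl}. In the situation of (1), these results and Corollary \ref{cor:key}(2) identify the multiplicity with $\Hb^1(\BL_\sigma\otimes\CU_V)\otimes\sigma$, where $\sigma=\JL^{\lalg}(V)$. The first factor is non-zero by Propositions \ref{prop:cusp} and \ref{prop:spe}. It remains to show that it is the dual of a Banach space.

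Put $\CF=\BL_\sigma\otimes\CE_\lambda(M^*)$. The space $E=\rH^1(\BH,\BL_\sigma\otimes\CU_V)$ is the inverse limit of the Banach spaces $\rH^1_{\et}(Z,\BL_\sigma\otimes V^*(1))$. Fix a $G$-stable lattice in $\BL_\sigma\otimes V^*(1)$, and let $E^+\subset E$ be the image of its cohomology. Then $E^+$ consists of the classes which are integral on every $Z$. It is closed, bounded and $G$-stable. By (B2), $E^+[1/p]=\Hb^1(\BL_\sigma\otimes\CU_V)$.

By \eqref{eq:fund} and Lemma \ref{lem:sen}(2), there is an exact sequence of Fr\'echet spaces
\[
\bigoplus\nolimits_\tau\CV_\tau(\BH)\to E\to\rH^1(\BH,\CF)\to\bigoplus\nolimits_\tau\CV_\tau(\BH).
\]
The outer terms are nuclear, and so is $\rH^1(\BH,\CF)$ by Lemma \ref{lem:haus}. Hence $E$ is nuclear and $E^+$ is compact. Put $\Pi(V)=\Hom^{\rm cont}_{\CO_L}(E^+,L)$. By Schikhof duality \cite{ST}, it is a unitary Banach representation of $G$ with dual $E^+[1/p]$.
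\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norms}]
Here $M=M_\sigma$, so $\rH^0(\BH,\CF)=0$ by Proposition \ref{prop:hk}. In the special case $W_\sigma^*$ has no non-zero bounded vector. So Lemma \ref{lem:haus} and Proposition \ref{prop:hk} give an injection $\Hb^1(\CF)\to\pi_\sigma^*$.

Let $y_i\in\Pi(V_i)'$ be elements which are not all zero, and discard the indices with $y_i=0$. The $V_i$ are irreducible and pairwise non-isomorphic. So $(y_i)$ is an injective map from $\bigoplus V_i$ to $\rH^1_{\et}(\BH_C,\BL_\sigma(1))$. Apply Corollary \ref{cor:key}(3) to the sum map $\bigoplus\CU_{V_i}\to\CE_\lambda(M^*)$. It shows that $\sum y_i\ne0$ in $\Hb^1(\CF)$.

Thus $\bigoplus_i\Pi(V_i)'\to\pi_\sigma^*$ is injective. It is continuous on the compact unit balls, so it is the transpose of a $G$-map $\pi_\sigma\to\bigoplus_i\Pi(V_i)$ with dense image. Each $\Pi(V_i)$ is non-zero and $\pi_\sigma=\LL(M)\otimes W_\lambda$ is irreducible. So each component of this map is injective.
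\end{proof}

\end{document}
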